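# Energy and Space Lower Bounds for Quantum Algorithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every deterministic computation can be run without erasing anything, at a polynomial cost in time and a logarithmic factor in space. We show that this fails for quantum computation relative to a classical oracle. We give a partial Boolean function that is computed with $O(T)$ queries and $O(n)$ qubits when qubits may be reset. Every algorithm for it that makes at most $2^{n/200}$ queries has space plus energy $\Omega(nT)$, where energy counts erased bits. Storing every discarded qubit is therefore optimal up to a constant factor. A separation of this kind was previously known only for a quantum oracle. The same method gives a tight space hierarchy for quantum query algorithms, even when erasure is free. For example, some partial function on $N$ bits takes $O(\lg N)$ queries in space $O(\lg^2 N)$, but needs $N^{\Omega(1)}$ queries once the space is smaller by a constant factor.

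## 1 Introduction

**Landauer cost.** Erasing a bit dissipates a fixed minimum amount of heat [Lan61]. Following Li and Vitányi [LV96], Demaine, Lynch, Mirano, and Tyagi [DLMT16] treat the number of erased bits as a third resource of an algorithm, next to time and space, and call it *energy*. Their central tool exchanges energy for space. An algorithm *logs* the bits it would have erased, and later *unrolls* its steps to recover the space. Logging everything costs space proportional to time, but deterministic algorithms can do much better. Bennett [Ben89] simulates time $t$ and space $S$ with no erasure in time $\mathrm{poly}(t)$ and space $O(S\lg t)$, and his simulation works relative to any oracle.

**Reversible quantum computing.** For quantum algorithms, complete logging is known as deferring measurements. A basic question is whether measurements and resets can be removed in a way that is efficient in both time and space. Fefferman and Remscrim [FR21] remove them in space $O(S)$ but time $\mathrm{poly}(t,2^S)$; see also [GRZ21]. Girish and Raz [GR22] achieve space $O(S\lg t)$ and polynomial time for measurements that erase nothing, but their simulation does not allow resets.

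The strongest negative result is due to Zhandry [Zha24]. He constructs a *quantum* oracle, a black-box unitary that produces Haar-random states, relative to which a unitary simulation needs space $\Omega(t)$ or time $2^{\Omega(S)}$. The obstacle there is that the oracle's outputs cannot be copied. A classical oracle returns bits, which can be copied, and copying is what Bennett's method needs. Separations by quantum oracles need not have classical counterparts [AK25]. To our knowledge it has remained open whether a quantum analogue of Bennett's theorem holds for algorithms whose input is an ordinary bit string.

**Space lower bounds.** A related question is whether quantum query algorithms need much memory at all. Most known trade-offs concern problems with long outputs, from [KŠW07] to [BHK26], and Aaronson [Aar21] points to decision problems as needing new techniques. Hao, Huang, and Liu [HHL26] proved a trade-off for short outputs, and Gao, Ji, and Xie [GJX26] proved one for a total Boolean function. Magniez and Zur [MZ26] treat collision finding under a symmetry assumption on the algorithm. In these results, limiting the space raises the number of queries polynomially. Hao, Huang, and Liu raise the possibility of an exponential gap.

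**Our results.** We settle the classical-oracle question and obtain an exponential gap for space. We define two partial Boolean functions on $N=2^{\Theta(n)}$ bits. Table 1 summarizes their complexity.

1. **Energy.** $\mathrm{Chain}_T$ is computed with $O(nT)$ gates on $O(n)$ qubits. Every algorithm with at most $2^{n/200}$ queries, space $S$, and energy $E$ satisfies $S+E>nT/8$. For $E=0$ this gives Zhandry's parameters with a classical oracle. The bound is tight for every division between space and energy.
2. **Space.** $\mathrm{Recall}_w$ is computed with $O(w)$ queries in space $O(nw)$. In space $nw/8$ it needs more than $2^{n/200}$ queries, however much the algorithm erases.

| Algorithm | Queries | Space (qubits) | Energy (bits) | Thm. |
|---|---|---|---|---|
| Chain, erasing | $O(T)$ | $O(n)$ | $O(nT)$ | 5.1 |
| Chain, logging | $O(T)$ | $O(nT)$ | $0$ | 5.1 |
| Chain, lower bound | $\le 2^{n/200}$ | $S$ | $>nT/8-S$ | 5.2 |
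| Recall, logging | $O(w)$ | $O(nw)$ | $0$ | 6.2 |
| Recall, lower bound | $\le 2^{n/200}$ | $>nw/8$ | any | 6.3 |

*Table 1: Summary of results. The input length is $2^{\Theta(n)}$, and $\lg$ is $\log_2$.*

**Techniques.** Unrolling saves space because a deleted value can be computed again. We build problems whose steps cannot be repeated: each step is a round of Fourier sampling that returns a random name. We show that the state of any successful algorithm depends on a long sequence of such steps. We then bound this dependence by expanding it over all orders in which the steps could occur. Orders in which many names are used before they are created have small weight. The other orders have small weight when the algorithm is unrolled, and unrolling loses only a factor of two for each stored or erased bit.

Several ingredients come from earlier work. The unpredictability of Fourier samples underlies certified randomness [AH23, BBFGT26]. Hiding a sparse vector in the spectrum of a Boolean oracle goes back to Forrelation and state synthesis [Aar10, INNRY22], and our distribution is close to those of [Zha25, BHNZ25]. Our records are a form of compressed oracle [Zha19]. Bansal and Sinha [BS21] use derivatives along paths, and Girish [Gir25] bounds Fourier coefficients of algorithms with few clean qubits. Frank and Ammer [FA17] run classical reversible machines backward to prove oracle lower bounds. Replacing the memory by the identity matrix is from [Aar05, KŠW07]. Section 6 uses names as one uses hash pointers [Mer87].

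**Consequences.** No relativizing argument can extend the simulations of Bennett or of Girish and Raz to quantum algorithms with resets. In space-bounded query complexity, the common assumption that an algorithm is unitary can raise the number of queries exponentially. These are query-model results about promise problems, and we make no unrelativized claim.

**Guide.** Section 2 defines the model, and Section 3 builds the step used by both problems. Section 4 develops the lower-bound techniques. Sections 5 and 6 apply them to energy and to space, and can be read in either order. Section 7 lists open problems.

## 2 Energy Model

### 2.1 Energy of a Channel

The *energy* of a quantum channel $\Phi$ on $S$ qubits is
$$\mathrm{en}(\Phi)=\lg\|\Phi(I)\|,$$
where $\|\cdot\|$ is the operator norm. This quantity is known as a thermodynamic work cost [FDOR15]. For a classical gate it is the logarithm of the size of the largest preimage. It therefore agrees with the cost in [DLMT16] when all nonempty preimages have the same size. Unitaries and measurements that leave the measured qubit in place have energy $0$. Resetting one qubit has energy $1$.

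**Lemma 2.1.** *Energy is nonnegative and subadditive under composition. For every $\rho\succeq0$, the adjoint map satisfies $\operatorname{Tr}\Phi^\dagger(\rho)\le2^{\mathrm{en}(\Phi)}\operatorname{Tr}\rho$.*

*Proof.* The matrix $\Phi(I)$ has the same trace as $I$, so its norm is at least $1$. Subadditivity follows by applying a second channel to $\Phi(I)\preceq2^{\mathrm{en}(\Phi)}I$. Finally, $\operatorname{Tr}\Phi^\dagger(\rho)=\operatorname{Tr}(\rho\,\Phi(I))$. ∎

### 2.2 Energy Query Model

The input is a string $X\in\{0,1\}^N$. An algorithm with space $S$ has $S$ qubits, which include an address register and all classical memory. A query maps $|z\rangle\mapsto(-1)^{X_z}|z\rangle$ on the address register. Some addresses are idle, with $X_z=0$, so this is equivalent to the usual XOR query.

A $q$-query algorithm starts in $|0^S\rangle$ and applies arbitrary input-independent channels $\Phi_0,\dots,\Phi_q$, with one query between consecutive channels. It then measures one qubit. Its energy is $E=\sum_t\mathrm{en}(\Phi_t)$. It computes a partial function if it errs with probability at most $1/3$ on every input in the domain.

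### 2.3 Logging

A reset can be replaced by a swap with a fresh qubit, which trades one bit of energy for one qubit of space. The same works for an algorithm that decides at run time when to erase.

**Lemma 2.2.** *Suppose an algorithm uses $S$ qubits and consists of unitaries, queries, measurements, and resets conditioned on a measured qubit. If every run performs at most $L$ resets, then it can be simulated with the same number of queries, zero energy, and $S+L+\lceil\lg(L+1)\rceil$ qubits.*

*Proof.* Add a log of $L$ zero qubits and a pointer into it. To perform a conditional reset, measure the control. Controlled on its value, swap the target with the log cell under the pointer and increment the pointer. A used cell is never touched again, and the pointer is a function of earlier measurement outcomes. So the original qubits evolve as before. ∎

Our energy lower bound thus also bounds the number of adaptive resets, up to a constant factor.

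## 3 Unrepeatable Primitives

Throughout, $n$ is larger than a suitable absolute constant and $K=2^n$.

### 3.1 Tokens and Programs

A *program* has $T$ ordered steps, where $2\le T\le K$. A *token* is a triple $\tau=(s,c,j)$, consisting of a step $s$, a *content* $c\in\{0,1\}^{2n}$, and a *name* $j\in\{0,1\}^n$.

For each step $s$, the program specifies a set of *requests*. A request $x$ consists of $s$ and a list of at most 11 tokens of earlier steps, which $x$ *presents*. The program also assigns a content $c(x)$ to each request. A *move* is a pair $e=(x,j)$ of a request and a name. It *issues* the token $\mathrm{out}(e)=(s,c(x),j)$.

The input $X$ consists of three tables of bits, of total size $N=2^{\Theta(n)}$:

- $\mathrm{Ver}(\tau,p)$, for tokens $\tau$ and $p\in\{0,1\}^n$;
- $\mathrm{Ans}(\tau,p)$, for tokens $\tau$ of the last step and $p\in\{0,1\}^n$;
- $\mathrm{Four}(x,p,u)$, for requests $x$, lists $p$ with one $n$-bit string per presented token, and $u\in\{0,1\}^{2n}$.

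Each token will have a secret *password* $r_\tau\in\{0,1\}^n$. We call $p$ *correct* if it consists of the passwords of the tokens in the address. For a request $x$ with correct $p$, write
$$F_x(u)=(-1)^{\mathrm{Four}(x,p,u)},\qquad \widehat F_x(y)=\mathbb E_u\big[F_x(u)(-1)^{u\cdot y}\big].$$
For a move $e=(x,j)$, write $y_e=(j,r_{\mathrm{out}(e)})\in\{0,1\}^{2n}$.

The *promise* is that there are passwords and a bit $b$ with the following properties.

1. All three tables are $0$ when $p$ is incorrect. When $p$ is correct, $\mathrm{Ver}=1$ and $\mathrm{Ans}=b$.
2. Every request $x$ satisfies $\sum_j\widehat F_x(y_{(x,j)})^2\ge1/144$.

The *function of the program* maps such an input to $b$.

### 3.2 Executing a Step

**Theorem 3.1.** *Given a request $x$ and the passwords it needs, one attempt with two queries and $O(n)$ scratch qubits obtains a token $\mathrm{out}(x,j)$ and its password with probability at least $1/144$. The attempt reports whether it succeeded. A total of $1500T$ attempts completes $T$ steps with probability at least $0.9$.*

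*Proof.* An attempt is as follows.

```
Attempt(x, p):
    prepare the uniform superposition over u
    query Four(x, p, u)
    apply Hadamard gates to u and measure, obtaining (j, p')
    if Ver(out(x, j), p') = 1: keep out(x, j) and p'
    reset the scratch qubits
```

The outcome $y$ has probability $\widehat F_x(y)^2$, so the promise gives the success probability. The expected number of attempts for $T$ steps is at most $144T$, and Markov's inequality gives the last claim. ∎

### 3.3 The Hard Distribution

Choose the bit $b$ and all passwords uniformly. For each move $e$ choose $g_e$ uniformly from $[-1,1]$, and for each address $z$ of Four choose $\theta_z$ uniformly from $[0,1]$. All choices are independent. Put
$$v_{x,u}=\frac1{\sqrt K}\sum_j g_{(x,j)}(-1)^{u\cdot y_{(x,j)}},\qquad \beta(v)=\frac12-\frac{\tanh v}{4}\in\Big[\frac14,\frac34\Big].$$
For $z=(x,p,u)$ with correct $p$, set $\mathrm{Four}(z)=1$ exactly when $\theta_z<\beta(v_{x,u})$. Part 1 of the promise determines all other entries.

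**Theorem 3.2.** *For either value of $b$, this input satisfies the promise with probability $1-o(1)$.*

*Proof.* Fix the passwords and a request $x$, and write $g\in[-1,1]^K$ for the variables $g_{(x,j)}$. By Cauchy–Schwarz,
$$Z:=\mathbb E_u[F_x(u)\,v_{x,u}]=\frac1{\sqrt K}\sum_jg_{(x,j)}\widehat F_x(y_{(x,j)})\le\Big(\sum_j\widehat F_x(y_{(x,j)})^2\Big)^{1/2}.$$
So it suffices to show $Z\ge1/12$. Given $g$, the mean of $Z$ is $G(g)/2$, where $G(g)=\mathbb E_u[v_{x,u}\tanh v_{x,u}]$.

For fixed $u$ we have $\mathbb E_g v_{x,u}^2=1/3$ and $\mathbb E_gv_{x,u}^4\le1/3$. Since $v\tanh v\ge v^2-v^4/3$, we get $\mathbb E\,G\ge2/9$.

The strings $y_{(x,j)}$ are distinct, so $\mathbb E_uv_{x,u}^2=|g|^2/K$ for every real vector $g$. The function $v\tanh v$ is $2$-Lipschitz, so $G$ is $(2/\sqrt K)$-Lipschitz in the Euclidean norm. The vector $g$ is a $1$-Lipschitz image of a standard Gaussian vector. By Gaussian concentration, an $L$-Lipschitz function of such a vector falls $\varepsilon$ below its mean with probability at most $e^{-\varepsilon^2/2L^2}$. Hence $G\ge1/5$ except with probability $e^{-\Omega(K)}$.

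Given $g$, the quantity $Z$ is a linear combination of independent signs whose squared coefficients sum to at most $K^{-2}$. By Hoeffding's inequality, $Z\ge G/2-1/60$ except with probability $e^{-\Omega(K^2)}$. Then $Z\ge1/10-1/60=1/12$. A union bound over the $2^{O(n)}$ requests finishes the proof. ∎

## 4 Lower Bound Techniques

Fix a program and an algorithm with space $S$, energy $E$, and $1\le q\le K^{1/200}$ queries. Dilate each channel to an isometry into a fresh environment register, so that the state is a unit vector for every input. The environment is not counted in $S$. Set
$$\eta=(400q)^{-2},\qquad\Lambda=2/\eta,\qquad\lambda=q\Lambda.$$
Since $\lambda=320000\,q^3$ and $n$ is large,
$$\lambda\le K^{1/64}.\tag{1}$$

### 4.1 Smoothing

We first make the oracle differentiable in the variables $g_e$. Fix a smooth function $h$ that is $0$ on $(-\infty,0]$, is $1$ on $[1,\infty)$, and has $|h'|\le2$. The *smooth oracle* $\widetilde O$ multiplies address $z$ by a phase $o_z$. For an address $z=(x,p,u)$ of Four with correct $p$,
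$$o_z=\exp\Big(i\pi\,h\Big(\frac{\beta(v_{x,u})-\theta_z}{\eta}\Big)\Big).$$
At every other address, $o_z=(-1)^{X_z}$. Write $\partial_e$ for the derivative in $g_e$. Since $|\beta'|\le1/4$,
$$|\partial_eo_z|\le\Lambda/\sqrt K.\tag{2}$$
This derivative vanishes unless $z$ is an address of Four with the same request as $e$.

**Lemma 4.1.** *For either value of $b$, replacing the true oracle by $\widetilde O$ changes the final state by at most $1/100$ in expected Euclidean distance.*

*Proof.* Condition on $g$, $r$, $b$, and $X$. This fixes every state of the true run. The two oracles differ at $z=(x,p,u)$ only if $p$ is correct and $\beta(v_{x,u})-\eta<\theta_z<\beta(v_{x,u})$. In that case $X_z=1$, and given $X_z=1$ the variable $\theta_z$ is uniform on an interval of length at least $1/4$. So each address differs with conditional probability at most $4\eta$.

The difference of the two oracles, applied to a state of the true run, therefore has expected squared norm at most $16\eta$. The hybrid argument [BBBV97] sums these errors over the queries, giving $4q\sqrt\eta=1/100$. ∎

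### 4.2 Records

From now on we use the smooth oracle and fix $\theta$ and $b$. Let $\Psi_t$ be the state just before query $t$, viewed as a vector-valued function of $(g,r)$. We write $|\cdot|$ for the Euclidean norm at one point $(g,r)$, and $\|\Psi\|^2=\mathbb E_{g,r}|\Psi|^2$.

For each move $e$ and token $\tau$, define
$$Q_e=I-\mathbb E_{g_e},\qquad Q_\tau=I-\mathbb E_{r_\tau}.$$
These are commuting orthogonal projections. They also commute with every operation that does not depend on the input.

A *record* is a pair $(\Gamma,A)$ of a set of moves and a set of tokens. It indexes the joint eigenspace on which $Q_e=1$ exactly for $e\in\Gamma$, and $Q_\tau=1$ exactly for $\tau\in A$. The *weight* of a set of records is the squared norm of the projection of $\Psi_t$ onto their eigenspaces. The initial state has the record $(\emptyset,\emptyset)$.

### 4.3 Unrolling

A *pattern* is a set $\mathcal W$ of $m$-tuples $W=(e_1,\dots,e_m)$ of moves, where the moves within each tuple have distinct requests. Put $Q_W=Q_{e_1}\cdots Q_{e_m}$. The weight of the records whose $\Gamma$ contains some tuple of $\mathcal W$ is at most $\sum_{W\in\mathcal W}\|Q_W\Psi_t\|^2$.

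A *schedule* $\sigma$ assigns distinct query times in $\{1,\dots,t-1\}$ to the $m$ positions. We say that position $i$ is *determined* by a set of positions if any two tuples of $\mathcal W$ that have the same moves in those positions have the same name in position $i$. For a schedule $\sigma$ and a time $a$, define three counts:

- $k^{\rightarrow}_\sigma$ is the number of positions determined by the positions scheduled before them;
- $k^{\leftarrow}_\sigma$ is the number of positions determined by the positions scheduled after them;
- $k^{a}_\sigma$ is the number of positions scheduled at or before $a$ that are determined by the positions scheduled after $a$.

**Theorem 4.2.** *For every pattern,*
$$\sum_{W\in\mathcal W}\|Q_W\Psi_t\|^2\le\lambda^{2m}\max_\sigma\ \min\Big\{K^{-k^\rightarrow_\sigma},\ \ 2^{S+E}K^{-k^\leftarrow_\sigma},\ \ \min_a2^SK^{-k^a_\sigma}\Big\}.$$
*If there is no schedule, the sum is zero.*

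*Proof.* The Poincaré inequality for the uniform measure on $[-1,1]$ says that $\mathbb E|\phi-\mathbb E\phi|^2\le(4/\pi^2)\,\mathbb E|\phi'|^2$. Thus $\|Q_e\Psi\|\le\|\partial_e\Psi\|$. Since $\partial_e$ commutes with $Q_{e'}$ for $e'\ne e$, induction gives
$$\|Q_W\Psi_t\|\le\|\partial_{e_1}\cdots\partial_{e_m}\Psi_t\|.$$

Let $V_e=\partial_e\widetilde O$. Each phase $o_z$ involves the moves of at most one request, so $\partial_e\partial_{e'}\widetilde O=0$ when $e$ and $e'$ have different requests. The product rule gives
$$\partial_{e_1}\cdots\partial_{e_m}\Psi_t=\sum_\sigma\Psi^{W,\sigma},$$
where $\Psi^{W,\sigma}$ is obtained by replacing query $\sigma(i)$ with $V_{e_i}$ for each $i$. There are at most $q^m$ schedules. By Cauchy–Schwarz,
$$\sum_W\|Q_W\Psi_t\|^2\le q^{2m}\max_\sigma\ \sup_{g,r}\ \sum_W|\Psi^{W,\sigma}|^2.\tag{3}$$

Fix $\sigma$, $g$, and $r$, and renumber the positions in time order. Let $\mathcal V_e(\rho)=V_e\rho V_e^\dagger$ and $\rho_0=|0^S\rangle\langle0^S|$. Then
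$$|\Psi^{W,\sigma}|^2=\operatorname{Tr}\big[\mathcal C_m\mathcal V_{e_m}\mathcal C_{m-1}\cdots\mathcal V_{e_1}\mathcal C_0(\rho_0)\big].\tag{4}$$
Here the $\mathcal C_i$ are channels on $S$ qubits, made of the algorithm's channels and the remaining queries. They do not depend on $W$, and their energies sum to at most $E$.

Let $\Pi_x$ project onto the addresses of Four with request $x$. These projections are mutually orthogonal. By (2), $V_e^\dagger V_e=V_eV_e^\dagger\preceq(\Lambda^2/K)\Pi_x$ for $e=(x,j)$. So if a set $\mathcal M$ of moves contains at most $\kappa$ moves for each request, then for all $\rho\succeq0$,
$$\sum_{e\in\mathcal M}\operatorname{Tr}\mathcal V_e(\rho)\le\frac{\kappa\Lambda^2}K\operatorname{Tr}\rho.\tag{5}$$
The same holds for the adjoint maps $\mathcal V_e^\dagger$. We can always take $\kappa=K$, and we can take $\kappa=1$ when the name is fixed. We now bound the sum of (4) over $W$ in three ways.

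*Forward.* Fix $e_1,\dots,e_{m-1}$ and use (5) to sum over the moves $e_m$ that complete a tuple of $\mathcal W$. Then sum over $e_{m-1}$, and so on. The channels preserve the trace. Each position contributes $\Lambda^2$, or $\Lambda^2/K$ if the earlier positions determine it. The total is at most $\Lambda^{2m}K^{-k^\rightarrow_\sigma}$.

*Backward.* Since $\rho_0\preceq I$, the quantity (4) is at most
$$\operatorname{Tr}\big[\mathcal C_m\mathcal V_{e_m}\cdots\mathcal V_{e_1}\mathcal C_0(I)\big]=\operatorname{Tr}\big[\mathcal C_0^\dagger\mathcal V_{e_1}^\dagger\cdots\mathcal V_{e_m}^\dagger\mathcal C_m^\dagger(I)\big].$$
The right side is the unrolled algorithm, started on a matrix of trace $2^S$. Apply the forward argument to it. By Lemma 2.1, the maps $\mathcal C_i^\dagger$ multiply the trace by at most $2^E$ in all. The total is at most $\Lambda^{2m}2^{S+E}K^{-k^\leftarrow_\sigma}$.

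*Across time $a$.* Split each tuple into the $m^-$ moves scheduled at or before $a$ and the $m^+$ later moves. Fix the late part. This fixes the names in $k^a_\sigma$ early positions. Sum the positive matrices reached at time $a$ over all early parts that complete a tuple. By the forward argument, this sum has trace at most $\Lambda^{2m^-}K^{-k^a_\sigma}$, so it is at most that multiple of $I$. Now sum over the late parts, using the forward argument started on $I$. This contributes $\Lambda^{2m^+}2^S$. The total is at most $\Lambda^{2m}2^SK^{-k^a_\sigma}$.

Substituting the three bounds into (3) proves the theorem. ∎

Taking the pattern of all single moves gives
$$\sum_e\|Q_e\Psi_t\|^2\le\lambda^2.\tag{6}$$

### 4.4 Soundness

We next show that the record behaves like a log that cannot be shortened: the move that created a token stays in the record as long as anything refers to that token.

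In a record $(\Gamma,A)$, a token is *issued* if some move of $\Gamma$ issues it. It is *mentioned* if it lies in $A$ or is presented by the request of some move of $\Gamma$. The record is *sound* if every mentioned token is issued. Let $P$ project onto the sound records.

**Theorem 4.3.** *For every $t$, we have $\|(I-P)\Psi_t\|\le2\lambda^2/\sqrt K$.*

*Proof.* Fix an address $z$, and let $R$ be the set of at most 11 tokens whose passwords it tests. Then $o_z=1$ unless all those passwords are correct. Write $P=P'+P''$, where $P'$ projects onto the sound records in which every token of $R$ is issued. We bound the effect of multiplying an arbitrary function $\psi$ by $o_z$ on each part.

*Some token of $R$ is not issued.* Split $P''\psi$ into orthogonal pieces $\psi^\tau$, according to the first token $\tau\in R$ that is not issued. By soundness $\tau\notin A$, so $\psi^\tau$ does not depend on $r_\tau$. The password given for $\tau$ is correct with probability $1/K$. Hence $\|(o_z-1)\psi^\tau\|\le2\|\psi^\tau\|/\sqrt K$. Since $(I-P)P''=0$, Cauchy–Schwarz gives
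$$\|(I-P)\,o_zP''\psi\|^2\le\frac{44}K\|\psi\|^2.\tag{7}$$

*Every token of $R$ is issued.* If $z=(x,p,u)$ is an address of Four, put $e_j=(x,j)$ and $\tau_j=\mathrm{out}(e_j)$ for each name $j$. For other addresses these lists are empty. The tokens $\tau_j$ are distinct and belong to a later step than the tokens of $R$.

Suppose that multiplication by $o_z$ has a nonzero block from a record $(\Gamma,A)$ of $P'$ to a record $(\Gamma',A')$. Two facts restrict this block.

(a) The sets $\Gamma,\Gamma'$ agree outside $\{e_j\}_j$, and the sets $A,A'$ agree outside $R\cup\{\tau_j\}_j$. This holds because $o_z$ involves no other variables.

(b) If $e_j\notin\Gamma\cup\Gamma'$, then $A$ and $A'$ agree on $\tau_j$. Indeed, on this block $o_z$ acts as its average over $g_{e_j}$. The password $r_{\tau_j}$ enters $o_z$ only as a sign multiplying $g_{e_j}$, whose distribution is symmetric. So the average does not depend on $r_{\tau_j}$.

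Let $\tau$ be any token that is mentioned but not issued in $(\Gamma',A')$. We claim that $\tau=\tau_j$ for some $j$ with $e_j\in\Gamma\setminus\Gamma'$.

Suppose first that $\tau$ is none of the $\tau_j$. By (a), it is not issued in $(\Gamma,A)$ either, so $\tau\notin R$. The moves $e_j$ present only tokens of $R$, so by (a) the token $\tau$ is also mentioned in $(\Gamma,A)$. This contradicts soundness.

So $\tau=\tau_j$ for some $j$, and $e_j\notin\Gamma'$ because $\tau$ is not issued. If also $e_j\notin\Gamma$, then (a) and (b) show that $\tau$ is mentioned and not issued in $(\Gamma,A)$. This again contradicts soundness, and the claim follows.

Let $B_j$ project onto the records in which $j$ is the least name such that $\tau_j$ is mentioned and not issued. These projections are mutually orthogonal, and the claim gives
$$(I-P)\,o_zP'=\sum_jB_j\,(I-Q_{e_j})\,o_z\,Q_{e_j}P'.$$
Setting $g_{e_j}=0$ in $o_z$ gives a function that commutes with $Q_{e_j}$. By (2), that function differs from $o_z$ by at most $\Lambda/\sqrt K$ everywhere. So $(I-Q_{e_j})\,o_z\,Q_{e_j}$ has norm at most $\Lambda/\sqrt K$, and
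$$\|(I-P)\,o_zP'\psi\|^2\le\frac{\Lambda^2}K\sum_e\|Q_e\psi\|^2.\tag{8}$$

Apply (7) and (8) to the component of $\Psi_t$ at each address, and sum over the addresses. Using (6),
$$\|(I-P)\,\widetilde OP\Psi_t\|^2\le\frac{2(44+\Lambda^2\lambda^2)}K\le\frac{4\Lambda^2\lambda^2}K.$$
Thus each query increases the norm of the unsound part by at most $2\Lambda\lambda/\sqrt K$. The other operations leave that norm unchanged, and it starts at zero. Summing over at most $q$ queries proves the theorem. ∎

### 4.5 Finishing a Program

A record is *finished* if it is sound and some token of the last step is issued in it.

**Theorem 4.4.** *Suppose that for all $\theta$, $b$, and $t$, the finished records have weight at most $K^{-1/8}$ in $\Psi_t$. Then the algorithm does not compute the function of the program.*

*Proof.* Fix $\theta$. Let $\Pi$, which depends on $r$, project onto the addresses of Ans with a correct password. The smooth oracles for $b=0$ and $b=1$ differ by $2\Pi$.

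Split $\Psi_t$ into its unsound part, its finished part, and the rest. In the rest, no token of the last step is issued, so none lies in $A$. That part is independent of the passwords of the last step, so $\Pi$ multiplies its norm by at most $K^{-1/2}$. With Theorem 4.3,
$$\|\Pi\Psi_t\|\le2\lambda^2K^{-1/2}+K^{-1/16}+K^{-1/2}.$$
By the hybrid argument, the final states for $b=0$ and $b=1$ differ in norm by at most $2q$ times this bound. By (1) and $q\le K^{1/200}$, that is $o(1)$.

The acceptance probabilities of two unit vectors differ by at most their distance. Averaging over $\theta$ and applying Lemma 4.1 twice, the true acceptance probabilities for $b=0$ and $b=1$ differ by at most $0.02+o(1)$. By Theorem 3.2, an algorithm computing the function has a gap of at least $1/3-o(1)$. ∎

## 5 Energy

Consider the program in which every content is zero, step 1 presents nothing, and each step $s>1$ presents any one token of step $s-1$ with zero content. Let $\mathrm{Chain}_T$ be its function, for $2\le T\le2^n$.

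**Theorem 5.1.** *$\mathrm{Chain}_T$ can be computed with $O(T)$ queries, $O(nT)$ gates, $O(n)$ space, and $O(nT)$ energy. It can also be computed with $O(T)$ queries, $O(nT)$ space, and $0$ energy.*

*Proof.* Keep only the latest token and its password. Make $1500T$ attempts as in Theorem 3.1, replacing the stored token after each success and idling after step $T$. If step $T$ was completed, output the corresponding entry of Ans. Otherwise output $0$. Each attempt takes $O(n)$ gates and resets $O(n)$ qubits.

Logging every reset gives the second algorithm. Logging only some of them gives every intermediate division of $O(nT)$ between space and energy. ∎

**Theorem 5.2.** *Every algorithm that computes $\mathrm{Chain}_T$ with at most $2^{n/200}$ queries, space $S$, and energy $E$ has $S+E>nT/8$.*

*Proof.* Suppose that $S+E\le nT/8$. A finished record contains a move $e_T$ of the last step. Its request presents a token of step $T-1$. By soundness, that token is issued by a move $e_{T-1}\in\Gamma$. Continuing in this way, $\Gamma$ contains moves $e_1,\dots,e_T$, one for each step, such that the request of $e_{s+1}$ presents $\mathrm{out}(e_s)$. Let $\mathcal W$ be the pattern of all such tuples.

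For each $s<T$, position $s+1$ determines position $s$. Fix a schedule $\sigma$. If $s+1$ is scheduled before $s$, then $s$ counts toward $k^\rightarrow_\sigma$. Otherwise it counts toward $k^\leftarrow_\sigma$. So one of these two counts is at least $(T-1)/2\ge T/4$.

By Theorem 4.2 and (1), the finished records have weight at most
$$\lambda^{2T}\,2^{S+E}K^{-T/4}\le K^{T/32+T/8-T/4}=K^{-3T/32}\le K^{-1/8}.$$
Theorem 4.4 shows that the algorithm does not compute $\mathrm{Chain}_T$. ∎

**Corollary 5.3.** *There are a classical oracle and a unary language such that, on inputs of length $M$, the language is decided by uniform polynomial-size quantum oracle circuits with resets on $O(\lg^2M)$ qubits. No uniform polynomial-size family with at most $M$ qubits and $M$ resets decides it.*

*Proof.* Take $n=\lceil\lg^2M\rceil$ and $T=M$. Reserve the oracle strings that begin with a self-delimiting encoding of $M$ for an input to $\mathrm{Chain}_T$. Each such input will either be all zero or satisfy the promise. Put $1^M$ in the language when the input satisfies the promise with $b=1$. The first algorithm of Theorem 5.1 decides this language, because it rejects an all-zero input with certainty.

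Start with the empty oracle, and enumerate the uniform families within the stated bounds. For each family, choose a new large $M$ whose reserved strings are too long for the circuits handled earlier to query. With the rest of the oracle fixed, the circuit for length $M$ is a query algorithm for the reserved input. It makes $\mathrm{poly}(M)\le2^{n/200}$ queries and has $S+E\le2M+O(n)\le nT/8$. By Theorem 5.2 it errs on some input satisfying the promise, and we store that input. ∎

## 6 Space

An algorithm for Chain can escape the need for space by erasing. We now give a program that forces the algorithm to keep a log, unroll it, and consult its entries in a scattered order. Let $w$ be a multiple of $4$ with $4\le w\le2^n/3$.

**Lemma 6.1.** *There are nonempty sets $D_1,\dots,D_w\subseteq[w]$ of size at most $10$ such that, for every $Y\subseteq[w]$ of size $w/2$, the union $D(Y)=\bigcup_{k\in Y}D_k$ has size at least $3w/4$.*

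*Proof.* Form each $D_k$ from ten independent uniform samples. For a fixed $Y$, the set $D(Y)$ avoids a fixed set of size $w/4$ with probability $(3/4)^{5w}$. There are at most $4^w$ choices of the two sets, and $4^w(3/4)^{5w}<1$. ∎

The content of a token now consists of two $n$-bit fields, an *anchor* and a *pointer*. Fields that we do not specify are zero. The program has $3w$ steps, in the order $\mathsf L_1,\dots,\mathsf L_w,\mathsf U_w,\dots,\mathsf U_1,\mathsf C_1,\dots,\mathsf C_w$.

- **Log.** Step $\mathsf L_1$ presents nothing. For $i>1$, step $\mathsf L_i$ presents an $\mathsf L_{i-1}$ token. The new pointer is the name of that token.
- **Unroll.** Step $\mathsf U_w$ presents an $\mathsf L_w$ token, whose name becomes both the new anchor and the new pointer. For $i<w$, step $\mathsf U_i$ presents a $\mathsf U_{i+1}$ token and an $\mathsf L_{i+1}$ token, where the pointer of the first equals the name of the second. The new token takes its anchor from the first and its pointer from the second.
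- **Check.** Step $\mathsf C_k$ presents one $\mathsf U_i$ token for each $i\in D_k$, together with a $\mathsf C_{k-1}$ token if $k>1$. All presented tokens have the same anchor, which the new token inherits.

Let $\mathrm{Recall}_w$ be the function of this program.

**Theorem 6.2.** *$\mathrm{Recall}_w$ can be computed with $O(w)$ queries, $O(nw)$ space, and $0$ energy.*

*Proof.* Execute the steps in order using Theorem 3.1, and keep every token and password. If the log tokens have names $j_1,\dots,j_w$, then the $\mathsf U_i$ token has anchor $j_w$ and pointer $j_i$. So the stored tokens always form a request for the next step. At the end, query Ans. The $O(w)$ attempts reset $O(nw)$ qubits in all, and we log these resets. ∎

**Theorem 6.3.** *Every algorithm that computes $\mathrm{Recall}_w$ with at most $2^{n/200}$ queries has space $S>nw/8$, whatever its energy.*

*Proof.* Suppose that $S\le nw/8$. We bound the weight of the finished records.

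*Collisions.* Say that a record has a collision if $\Gamma$ contains two different moves with the same step and the same name. Two such moves have different requests, so these pairs form a pattern. Each position determines the other, so $k^\rightarrow_\sigma\ge1$ for every schedule. By Theorem 4.2, the records with a collision have weight at most $\lambda^4/K$.

*The pattern.* Take a finished record with no collision. By soundness, $\Gamma$ contains moves $c_w,\dots,c_1$ of the steps $\mathsf C_w,\dots,\mathsf C_1$, all with one anchor $\alpha$. The unroll tokens they present are issued and have anchor $\alpha$.

Trace one of these tokens back through the unroll steps. This gives a move $\ell_w\in\Gamma$ of step $\mathsf L_w$ with name $\alpha$. Tracing $\ell_w$ back gives moves $\ell_{w-1},\dots,\ell_1\in\Gamma$ such that $\ell_{i+1}$ presents $\mathrm{out}(\ell_i)$. Let $j_i$ be the name of $\ell_i$.

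We claim that every issued $\mathsf U_i$ token with anchor $\alpha$ has pointer $j_i$. For $i=w$, the pointer equals the anchor, which is $j_w$. For $i<w$, the issuing move presents an issued $\mathsf U_{i+1}$ token with anchor $\alpha$. By downward induction, its pointer is $j_{i+1}$. So the move also presents an issued $\mathsf L_{i+1}$ token named $j_{i+1}$. Since there is no collision, that token is $\mathrm{out}(\ell_{i+1})$, whose pointer is $j_i$. This proves the claim.

Thus $\Gamma$ contains a tuple $(\ell_1,\dots,\ell_w,c_1,\dots,c_w)$, with one move for each log step and each check step, that has the following property. Whenever $i\in D_k$, the pointer of the $\mathsf U_i$ token presented by $c_k$ is the name of $\ell_i$. Let $\mathcal W$ be the pattern of all such tuples. In this pattern, $c_k$ determines $\ell_i$ for every $i\in D_k$.

*The schedules.* Fix a schedule $\sigma$, and let $a$ be the time of the $(w/2)$-th check move. Let $Y^-$ index the check moves scheduled at or before $a$, and let $Y^+$ index the others. By Lemma 6.1, the set $J=D(Y^-)\cap D(Y^+)$ has size at least $w/2$.

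Let $i\in J$. If $\ell_i$ is scheduled after $a$, then an earlier check move determines it, so it counts toward $k^\rightarrow_\sigma$. Otherwise a check move after $a$ determines it, so it counts toward $k^a_\sigma$. One of these two counts is therefore at least $w/4$.

Neither of the corresponding bounds in Theorem 4.2 involves the energy. With (1), the finished records have weight at most
$$\frac{\lambda^4}K+\lambda^{4w}\,2^SK^{-w/4}\le K^{-15/16}+K^{-w/16}\le K^{-1/8}.$$
Theorem 4.4 shows that the algorithm does not compute $\mathrm{Recall}_w$. ∎

**Corollary 6.4.** *There is a constant $c>0$ and a family of partial Boolean functions on $N$ bits that can be computed with $O(\lg N)$ quantum queries in space $O(\lg^2N)$, but need $N^{\Omega(1)}$ queries in space $c\lg^2N$.*

*Proof.* Take $w=4\lceil n/4\rceil$ in Theorems 6.2 and 6.3, and use $N=2^{\Theta(n)}$. ∎

Other choices of $w$ place the threshold, up to a constant factor, anywhere from $\lg N$ to a fixed power of $N$. The threshold is also as high as it can be for the given number of queries, by a standard observation. The purified state of a $q$-query algorithm is a polynomial of degree at most $q$ in $X$. At each time it therefore lies in a fixed subspace of dimension at most $(N+1)^q$, and so the algorithm can be run on $O(q\lg N)$ qubits. For $q=O(w)$, this is $O(nw)$.

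## 7 Future Directions

Both of our functions have a promise, and their inputs have planted structure. Is there a total function whose small-space algorithms must erase? Can either separation be proved for a search problem relative to a uniformly random oracle, which is the setting of [HHL26]?

An unconditional version of Theorem 5.2 without an oracle would separate quantum logarithmic space from quantum polynomial time [Zha24]. A more realistic goal is to build the step of Section 3 from a cryptographic assumption.

Finally, we have not optimized the constants. It would be interesting to find the exact trade-off as the number of queries approaches the $2^{n/2}$ that Grover search needs to find a password directly.
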